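# Artin spheres and a motivic Hopkins–Mahowald theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mod 2 motivic Eilenberg–Mac Lane spectrum is a motivic Thom spectrum over every base on which 2 is invertible. The same holds $p$-locally for $\mathrm M\mathbb F_p$ and $\mathrm M\mathbb Z_{(p)}$ whenever $p$ is invertible. The spherical fibration lives on a simplicial scheme of squarefree polynomials, whose layers are Thom spaces of Artin spheres. We identify its Thom spectrum by a deformation argument. The generic fiber is the classical Hopkins–Mahowald theorem, and the special fiber is a calculation in André–Quillen homology.

## 1. Introduction

Ordinary homology is a bordism theory, and the space which carries its tangential structure is remarkably small.

**Theorem 1.1** (Mahowald, Hopkins; see [Mah77, MRS01, AB19]). *The Thom spectrum of the double loop map $\Omega^2S^3\to B\mathrm{GL}_1(\mathbb S_{(p)})$ extending $1-p\in\pi_1B\mathrm{GL}_1(\mathbb S_{(p)})$ is $\mathrm H\mathbb F_p$.*

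Behrens and Wilson proved a $C_2$-equivariant form of this theorem [BW18], and Hahn and Wilson treated cyclic $p$-groups [HW20]. A motivic form has been harder to find. Dundas, Hill, Ormsby and Østvær found torsion in the motivic Hochschild homology of $\mathrm M\mathbb F_p$ [DHOØ22]. Thus Bökstedt periodicity, a standard consequence of Theorem 1.1, has no literal motivic analog.

The closest result is due to Cranford [Cra26]. Over $\mathbb C$, he realizes $\mathrm M\mathbb F_p$ and $\mathrm M\mathbb Z_p^\wedge$ as Thom spectra *relative to* $\mathrm{MGL}_p^\wedge$. He leaves the absolute problem open.

**Question 1.2** ([Cra26, Question 1.1]). Is $\mathrm M\mathbb F_2\in\mathcal{SH}(k)$ the Thom spectrum of a motivic spherical fibration on some motivic space?

We show that the answer is yes for every field of characteristic different from 2.

**Theorem 1.3.** *Let $p$ be a prime. There are a simplicial smooth $\mathbb Z[1/p]$-scheme $X$, an infinite cyclic cover $\widetilde X\to X$ and a map $\varphi:X\to B\mathrm{GL}_1(\mathbf 1_{(p)})$ with the following properties over every $\mathbb Z[1/p]$-scheme.*

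1. *The Thom spectrum of $\varphi$ is $\mathrm M\mathbb F_p$.*
2. *The Thom spectrum of $\varphi|_{\widetilde X}$ is $\mathrm M\mathbb Z_{(p)}$.*
3. *If $p=2$, then $\varphi$ lifts to $B\mathrm{GL}_1(\mathbf 1)$, and the lift has Thom spectrum $\mathrm M\mathbb F_2$. Over a field, the lift extends to the motivic space $L_{\mathrm{mot}}X$ with the same Thom spectrum.*

The proof uses two ideas of Burklund, Hahn and Senger [BHS20]. The first is that the motivic counterpart of a real representation sphere is an *Artin* sphere, so that restricting to Tate spheres loses essential structure. The second is that Artin–Tate objects should be studied as deformations, with a topological generic fiber and an algebraic special fiber. They work over the point $\operatorname{Spec}\mathbb R$. We let the Artin sphere vary over a configuration space.

### 1.1. Artin spheres over configuration spaces

**Definition 1.4.** Let $\lambda=(\lambda_1,\dots,\lambda_j)$ be non-negative integers with sum $n$. Let $\mathbb A^\lambda\cong\mathbb A^n$ be the scheme of tuples $(f_1,\dots,f_j)$ of monic polynomials in $x$ of these degrees. Let $C_\lambda\subset\mathbb A^\lambda$ be the locus where $f_1\cdots f_j$ has invertible discriminant. Put
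$$X_j=\coprod_{\lambda\in\mathbb N^j}C_\lambda .$$
The outer faces discard $f_1$ or $f_j$, the inner faces multiply adjacent polynomials, and the degeneracies insert $1$. The cover $\widetilde X$ has $\widetilde X_j=\mathbb Z\times X_j$, with $d_0$ adding $\deg f_1$ to the integer.

This is the algebraic form of Segal's classifying space of a partial monoid [Seg73]. Filter $X$ by total degree and set $D_n=X^{\le n}/X^{\le n-1}$. If $F_n=C_{(1,\dots,1)}$ is the ordered configuration space of the line, then
$$(D_n)_j=(F_n)_+\wedge_{\Sigma_n}(S^1_j)^{\wedge n},$$
where the quotient is taken in schemes. So $D_n$ is a Thom space over $C_{(n)}$. Its fiber at $f$ is the smash power of the simplicial circle indexed by the roots of $f$.

**Example 1.5.** Suppose that 2 is invertible. Then $D_2$ is the suspended cofiber of $(F_2)_+\to(C_{(2)})_+$. Over $\mathbb R$, its fiber at $x^2+1$ is the Artin sphere $S^1\wedge S^{\mathbb C}$ of [BHS20].

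Up to $\mathbb A^1$-equivalence, $F_2\to C_{(2)}$ is the squaring map of $\mathbb G_m$. Hence $D_2$ has cells in bidegrees $(2,1)$ and $(3,1)$, which are those of $\xi_1$ and $\tau_1$ at the prime 2. The Thom space of a vector bundle on $C_{(2)}\simeq\mathbb G_m$ would have its two cells in different weights.

### 1.2. The deformation argument

**Recollection 1.6** ([Voe10, HKØ17, Spi18]). Over $\mathbb Z[1/p]$, the module $\mathrm M\mathbb F_p\otimes\mathrm M\mathbb F_p$ is free on the *Milnor monomials* $\prod_{i\ge0}\tau_i^{e_i}\prod_{i\ge1}\xi_i^{r_i}$, with $e_i\in\{0,1\}$. Here
$$|\tau_i|=(2p^i-1,p^i-1),\qquad|\xi_i|=(2p^i-2,p^i-1).$$
Give $\tau_i$ and $\xi_i$ *size* $p^i$. A monomial of size $n$ with $m$ factors, of which $e$ are $\tau_i$'s, has bidegree
$$(2(n-m)+e,\;n-m).\tag{1}$$
There are finitely many monomials in each weight.

Over $\mathbb C$, mod $p$ motivic cohomology is a module over $\mathbb F_p[\tau]$. The proof of Theorem 1.3 goes as follows.

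1. In Section 2 we construct $\varphi$, its Thom spectrum $T$, and a Thom class $\theta:T\to\mathrm M\mathbb F_p$.
2. In Section 3 we use the generic fiber to show that $\theta$ is injective on cohomology over $\mathbb C$.
3. In Section 4 we bound the special fiber of $D_n$ by the monomials of size $n$. This forces $\theta$ to be bijective on cohomology over $\mathbb C$.
4. In Section 5 we show that $T$ has no $\eta$-periodic part. Motivic cohomology could not detect such a part.
5. In Section 6 we pass from $\mathbb C$ to $\mathbb Z[1/p]$.

### 1.3. Consequences and questions

The filtration of $X$ gives motivic Brown–Gitler spectra.

**Corollary 1.7.** *Let $p=2$ and work over $\mathbb C$. The Thom spectrum of $X^{\le n}\to B\mathrm{GL}_1(\mathbf 1)$ is compact. Its homology maps isomorphically onto the span of the conjugates of the Milnor monomials of size at most $n$.*

We also obtain a motivic form of Steinberger's splitting. Compare the power operations of Bachmann, Elmanto and Heller [BEH22].

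**Corollary 1.8.** *If $E$ is a normed spectrum over a $\mathbb Z[1/2]$-scheme and $2=0$ in $\pi_{0,0}E$, then the unit of $E$ factors through $\mathrm M\mathbb F_2$. In particular, $E$ is a retract of $\mathrm M\mathbb F_2\otimes E$.*

Our argument does not work in characteristic $p$. For instance, $D_2$ is contractible in characteristic 2. Bachmann and Hopkins have determined the Steenrod algebra at the characteristic [BHop26], so the first of the following questions may be within reach.

**Question 1.9.** Is $\mathrm M\mathbb F_p$ a Thom spectrum in characteristic $p$? In characteristic zero, is $L_{\mathrm{mot}}X$ equivalent to $\Omega^{2,1}S^{3,1}$?

### Notations and conventions

The base is $S=\operatorname{Spec}\mathbb Z[1/p]$ unless another is named. A *space* is a Nisnevich sheaf of spaces on smooth schemes, and we identify a simplicial space with its colimit.

We write $\mathrm M\Lambda$ for Spitzweck's motivic cohomology spectrum, which is stable under base change [Spi18]. We put $\Lambda(w)[a]=\Sigma^{a,w}\mathrm M\Lambda$ and $M(Y;\Lambda)=\mathrm M\Lambda\otimes\Sigma^\infty_+Y$. The motive and cohomology of $D_n$ are always reduced. The groups $H^{a,w}$ have $\mathbb F_p$-coefficients, and $\mathcal A^{a,w}=H^{a,w}(\mathrm M\mathbb F_p)$.

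Complex Betti realization is denoted $\mathrm{Be}$. Connectivity refers to the homotopy $t$-structure.

## 2. Constructing the spherical fibration

In this section we build $\varphi$ out of the norms of Bachmann and Hoyois.

**Recollection 2.1** (see [BH21, §16]). Let $R$ be a commutative algebra in $\mathcal{SH}(S)$ and let $G=\mathrm{GL}_1(R)$. A map $Y\to BG$ with fiber $P$ has Thom spectrum
$$\mathrm{Th}(Y)=R\otimes_{\Sigma^\infty_+G}\Sigma^\infty_+P .$$
This construction preserves colimits and takes products to tensor products over $R$. It commutes with base change and Betti realization.

If $E$ is a commutative $R$-algebra, a nullhomotopy of $Y\to B\mathrm{GL}_1(E)$ gives a Thom class $\mathrm{Th}(Y)\to E$. It also gives an equivalence $E\otimes_R\mathrm{Th}(Y)\simeq E\otimes\Sigma^\infty_+Y$.

**Recollection 2.2** ([BH21, §§7, 12]). The sphere $\mathbf 1$ and its localization $\mathbf 1_{(p)}$ are normed spectra. For a normed spectrum $R$, the multiplicative monoid $\Omega^\infty R$ is a presheaf with finite étale transfers.

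The free such presheaf on a point is the stack $\mathrm{FEt}$ of finite étale covers. By the Yoneda lemma, a unit $v\in\pi_{0,0}R$ therefore determines a map of $\mathbb E_\infty$-monoids
$$N(v):(\mathrm{FEt},\sqcup)\to\mathrm{GL}_1(R),\qquad (Z\to U)\mapsto N_{Z/U}(v).$$

**Construction 2.3.** Let $R=\mathbf 1_{(p)}$. For $p=2$, put $\nu=N(-1)$.

For odd $p$, the symmetry $\epsilon$ of $\mathbb G_m\wedge\mathbb G_m$ gives idempotents $e_\pm=(1\mp\epsilon)/2$ and a splitting $R=R^+\times R^-$. Let $\nu:\mathrm{FEt}\to\mathrm{GL}_1(R)$ be $N(1-p)$ on the factor $R^+$ and $N(-1)$ on the factor $R^-$. The idempotent $e_-$ vanishes in $\mathrm M\mathbb Z_{(p)}$ and under $\mathrm{Be}$.

A point of $X_j$ determines a finite étale cover $V(f_1\cdots f_j)$, decomposed as $\coprod V(f_i)$. This gives a simplicial map from $X$ to the bar construction of $\mathrm{FEt}$. Define
$$\varphi:X\to B\mathrm{FEt}\xrightarrow{B\nu}B\mathrm{GL}_1(R),\qquad T=\mathrm{Th}(X),\qquad\widetilde T=\mathrm{Th}(\widetilde X).$$

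**Lemma 2.4.** *There are Thom classes $\theta:T\to\mathrm M\mathbb F_p$ and $\widetilde\theta:\widetilde T\to\mathrm M\mathbb Z_{(p)}$.*

*Proof.* The space $\mathrm{GL}_1(\mathrm M\mathbb Z_{(p)})$ is the constant sheaf $\mathbb Z_{(p)}^\times$. A map from $\mathrm{FEt}$ to it is determined on split covers, so $\nu$ induces $Z\mapsto(1-p)^{\deg Z}$. Thus $X\to B\mathbb Z_{(p)}^\times$ factors through the map $X\to B\mathbb Z$ classifying $\widetilde X$. It is null on $\widetilde X$, and it is null on $X$ after reduction modulo $p$. ∎

## 3. The generic fiber

In this section and the next we work over $\mathbb C$. The following is our only use of Theorem 1.1.

**Proposition 3.1.** *The map $\theta^*:\mathcal A^{a,w}\to H^{a,w}(T)$ is injective.*

*Proof.* Let $\mathrm{Fin}$ be the groupoid of finite sets. Taking complex points of covers gives a map of $\mathbb E_\infty$-monoids $\mathrm{Be}(\mathrm{FEt})\to\mathrm{Fin}$. This is an equivalence, because $B_{\text{ét}}\Sigma_n$ is motivically equivalent to the geometric classifying space [MV99, §4.2], whose complex points form $B\Sigma_n$. Hence $\mathrm{Be}(T)$ is the Thom spectrum of
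$$|X_\bullet(\mathbb C)|\to B\mathrm{Fin}\to B\mathrm{GL}_1(\mathbb S_{(p)}).$$
The second map is an $\mathbb E_\infty$-map which restricts to $1-p$ on the circle.

The space $X_j(\mathbb C)$ consists of finite subsets of the plane colored with $j$ colors. So $|X_\bullet(\mathbb C)|$ is the space of planar configurations labeled by $S^1$, which is the free $\mathbb E_2$-space $\Omega^2S^3$ on the pointed circle [Seg73]. Little disks act by disjoint union, so the first map is an $\mathbb E_2$-map. By Theorem 1.1, the unital map $\mathrm{Be}(\theta):\mathrm{Be}(T)\to\mathrm H\mathbb F_p$ is an equivalence.

Realization is injective on each bidegree of $H^{*,*}(\mathbb C)=\mathbb F_p[\tau]$. By Recollection 1.6 it is therefore injective on $\mathcal A^{a,w}$, and the proposition follows. ∎

## 4. The special fiber

The main result of this section is a bound on the cohomology of $D_n$.

**Theorem 4.1.** *There is a spectral sequence of $\mathbb F_p[\tau]$-modules, arising from a finite filtration, which converges to $H^{*,*}(D_n)$. Its first page is free. In each bidegree, it has at most as many generators as there are Milnor monomials of size $n$.*

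Before proving this, we record what it implies.

**Corollary 4.2.** *The map $\theta^*:\mathcal A^{*,*}\to H^{*,*}(T)$ is an isomorphism. Moreover, $H^{*,*}(D_n)$ is free over $\mathbb F_p[\tau]$, with generators in the bidegrees of the Milnor monomials of size $n$.*

*Proof.* Let $E_1(n)$ be the first page for $D_n$. Proposition 3.1, the Thom isomorphism and Theorem 4.1 give
$$\dim\mathcal A^{a,w}\le\dim H^{a,w}(X)\le\sum_n\dim H^{a,w}(D_n)\le\sum_n\dim E_1(n)^{a,w}\le\dim\mathcal A^{a,w}.$$
These numbers are finite, so they are equal. Therefore $\theta^*$ is bijective, each spectral sequence collapses, and each bound on the number of generators is attained. An extension of free modules is free. ∎

To prove Theorem 4.1 we resolve $F_n$ by diagonals and filter by their dimension. The relation between strict quotients of partition complexes and André–Quillen homology which appears here is familiar from work of Arone–Brantner [AB21] and Brantner–Mathew [BM19].

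### 4.1. Cycles with Artin coefficients

For a quasi-projective scheme $Y$ and $d\in\mathbb Z$, let $z_d(Y)$ be Bloch's cubical cycle complex. In degree $i$ it is free on the nondegenerate subvarieties of $Y\times\square^i$ of dimension $d+i$ which meet all faces properly.

These complexes are covariant for finite maps and satisfy localization [Blo94, Lev94]. For $Y$ smooth of dimension $n$ we have
$$H^{a,w}(Y)\cong H_{2w-a}\big(z_{n-w}(Y)/p\big).\tag{2}$$
This comes from an equivalence of complexes which is natural for étale maps [MVW06, Lecture 19]. The class $\tau$ acts by external product with a fixed cycle on $\square^2$.

Let $G$ be a finite group acting on $Y$, and let $N=\mathbb Z[B]$ for a finite $G$-set $B$. Put
$$z_d(Y;N)=z_d\big((Y\times B)/G\big).$$
Pushforward identifies $(z_d(Y)\otimes N\otimes\mathbb Q)_G$ with $z_d(Y;N)\otimes\mathbb Q$. We regard $z_d(Y;N)$ as a lattice in the former.

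**Lemma 4.3.** *Every $G$-linear map of permutation lattices $N\to N'$ carries $z_d(Y;N)$ into $z_d(Y;N')$. If $G$ acts freely on $Y$, then the transpose of a map of $G$-sets acts by flat pullback.*

*Proof.* Such linear maps are integer combinations of composites of maps of $G$-sets and their transposes. Maps of $G$-sets act by pushforward. It remains to treat the transpose of $G/H\to G/K$, where $H\subset K$.

Let $Z\subset Y\times\square^i$ be a subvariety. Let $D\subset K$ be its stabilizer and $I\subset D$ its pointwise stabilizer. The image of $Z$ modulo $K$ has class $[Z]/[D:I]$. The transpose sends this class to $\sum_{g\in H\backslash K}[gZ]/[D:I]$.

The coefficient of the image of $Z$ modulo $H$ in this sum is
$$\frac{[D:D\cap H]\,[D\cap H:I\cap H]}{[D:I]}=[I:I\cap H].$$
This is an integer, and it is $1$ for a free action. The same calculation applies to each $gZ$. ∎

Thus $z_d(Y;N)$ is strictly functorial in $N$. These maps commute with finite equivariant pushforward, restriction to invariant open subsets, and external product with cycles on a cube. All of these identities can be checked rationally.

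Let $W^j\cong\mathbb Z^j$ be the group of functions on $S^1_j$ vanishing at the base point. By (2) and Lemma 4.3,
$$H^{a,w}(D_n)\cong H_{2w-a}\operatorname{Tot}\big(z_{n-w}(F_n;(W^\bullet)^{\otimes n})/p\big),\tag{3}$$
where $G=\Sigma_n$. Throughout, cosimplicial degree $j$ counts as homological degree $-j$.

### 4.2. Resolution by diagonals

Order the partitions of $\{1,\dots,n\}$ so that the discrete partition is minimal. For a partition $P$, let $\mathbb A^P\subset\mathbb A^n$ be the subspace of points which are constant on its blocks. Let
$$Y_k=\coprod_{P_0\le\dots\le P_k}\mathbb A^{P_k},\qquad P_0\text{ discrete}.$$
After adding base points, these form a simplicial $\Sigma_n$-scheme over $\mathbb A^n$. It is the quotient of the simplicial scheme of all chains by the chains in which $P_0$ is not discrete.

**Lemma 4.4.** *Restriction to $F_n$ gives a quasi-isomorphism $z_d(Y_\bullet;N)\to z_d(F_n;N)$, natural in $N$.*

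*Proof.* Over $F_n$ only the constant chain contributes. By localization, it suffices to prove acyclicity over the locus of points with exactly $m$ distinct coordinates, for each $m<n$.

The components of this locus are indexed by partitions $P$ with $m$ blocks. Over the component of $P$, the fiber of $Y_\bullet$ is the nerve of $\{Q\le P\}$ modulo the nerve of its non-discrete elements. Both posets have terminal object $P$. Contracting to $P$ is $\Sigma_n$-equivariant as $P$ varies, which proves acyclicity. ∎

The components of dimension at least $m$ form a simplicial subobject of $Y_\bullet$. Write $Y^{(m)}_\bullet$ for the associated graded pieces.

Let $\mathrm{Sym}^+$ be the monad of nonunital commutative algebras. For such an algebra $A$, let
$$L_k(A)=(\mathrm{Sym}^+)^{\circ k}(A)$$
be the indecomposables of its bar resolution. Over $\mathbb F_p$, this simplicial vector space computes the André–Quillen homology of $\mathbb F_p\oplus A$ with coefficients in $\mathbb F_p$.

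We give a free module $W$ the zero multiplication and place it in size 1. We write $\Gamma^m$ for divided powers.

**Lemma 4.5.** *Naturally in a finitely generated free abelian group $W$, there is an $\mathbb F_p[\tau]$-linear quasi-isomorphism*
$$\mathbb F_p[\tau]\otimes\big(\Gamma^mL_\bullet(W/p)\big)_{\mathrm{size}\ n}\longrightarrow\bigoplus_dz_d(Y^{(m)}_\bullet;W^{\otimes n})/p .$$
*The generators map to cycles with $d=m$ and cubical degree zero.*

*Proof.* Choose a basis $B$ of $W$. The components of $(Y^{(m)}_k\times B^n)/\Sigma_n$ correspond to multisets of $m$ trees with $k$ levels and with $n$ leaves in all, the leaves being labeled by $B$. Such trees form the monomial basis of $L_k(W)$.

Suppose that the tree $t_i$ occurs $m_i$ times. The stabilizer of the corresponding copy of $\mathbb A^{P_k}$ acts on it through the full group $\prod\Sigma_{m_i}$. So the quotient is $\prod\mathrm{Sym}^{m_i}\mathbb A^1\cong\mathbb A^m$.

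Rationally, the group of $m$-cycles is the size $n$ part of $\mathrm{Sym}^m(L_k(W)\otimes\mathbb Q)$. This identification is natural in $W$ and compatible with the simplicial operators. Under it, the fundamental class of the quotient above is $\prod t_i^{m_i}/m_i!$. The lattice of $m$-cycles is therefore the size $n$ part of $\Gamma^mL_k(W)$.

Finally, the mod $p$ higher Chow groups of $\mathbb A^m$ are free over $\mathbb F_p[\tau]$ on the fundamental class. ∎

### 4.3. Derived divided powers

Let $V_0$ be the $\mathbb F_p$-vector space with one basis element of size $p^i$ for each $i\ge0$. Define $V_1$ in the same way, with $i\ge1$.

**Lemma 4.6.** *In each size and degree, the dimension of the total homology of $\Gamma^mL_\bullet(W^\bullet/p)$ is at most that of*
$$\bigoplus_{e+r=m}\textstyle\bigwedge^e(V_0)\otimes\Gamma^r(V_1),$$
*where the summand indexed by $e$ lies in degree $-e$.*

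*Proof.* We work over $\mathbb F_p$ and drop the reduction from the notation. In size $n$, every functor of $W$ below is polynomial of degree at most $n$. Its normalized cosimplicial complex therefore vanishes above degree $n$. Consequently, we may compute total homology by starting in either direction.

We use the décalage formulas [Ill71, I.4.3]. For a vector space $V$:

- the cohomology of $\Gamma^r(W^\bullet\otimes V)$ is naturally $\bigwedge^rV$, in cohomological degree $r$;
- the homotopy of $\bigwedge^rK(V,1)$ is $\Gamma^rV$, in degree $r$.

The first is dual to the usual formula for $\mathrm{Sym}^rK(V,1)$.

By the first formula, the map of algebras $\Gamma^{>0}(W^\bullet)\to W^\bullet$ is a quasi-isomorphism. It is therefore a homotopy equivalence of graded cosimplicial vector spaces, and it remains one after applying $\Gamma^mL_k$. So we may replace $L_\bullet(W)$ by
$$\mathcal L(W)=L_\bullet(\Gamma^{>0}W).$$

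The algebra $\Gamma(\mathbb F_p)$ is $\bigotimes_{i\ge0}\mathbb F_p[y_i]/(y_i^p)$, with $y_i$ of size $p^i$. Its André–Quillen homology is $V_0$ in degree 0 and $V_1$ in degree 1, and vanishes otherwise.

Since $\Gamma$ takes sums to tensor products, $\pi_*\mathcal L(W)$ is additive in $W$. An additive functor of finite-dimensional $\mathbb F_p$-vector spaces is determined by its value on $\mathbb F_p$. Hence, naturally in $W$,
$$\pi_0\mathcal L(W)=W\otimes V_0,\qquad\pi_1\mathcal L(W)=W\otimes V_1 .$$

The kernel of $\mathcal L(W)\to W\otimes V_0$ is thus naturally equivalent to $K(W\otimes V_1,1)$. Divided powers of an extension have a natural finite filtration. Applied to $\Gamma^m\mathcal L(W^\bullet)$, it has graded pieces equivalent to
$$\Gamma^e(W^\bullet\otimes V_0)\otimes\Gamma^r\big(W^\bullet\otimes K(V_1,1)\big),\qquad e+r=m .$$
The first factor has homology $\bigwedge^eV_0$ in degree $-e$. By the two décalage formulas, the second has homology $\Gamma^rV_1$ in degree $r-r=0$. The Künneth theorem finishes the proof. ∎

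*Proof of Theorem 4.1.* Use Lemma 4.4 to replace $F_n$ by $Y_\bullet$ in (3), and filter by $m$. By Lemma 4.5 the first page is free, and Lemma 4.6 bounds its generators.

A basis element of size $n$ in $\bigwedge^eV_0\otimes\Gamma^{m-e}V_1$ corresponds to a Milnor monomial of size $n$ with $m$ factors, of which $e$ are $\tau_i$'s. By (3), it contributes where $n-w=m$ and $2w-a=-e$. This is the bidegree (1). ∎

## 5. Killing $\eta$

The goal of this section is the following.

**Proposition 5.1.** *Over a prime field of characteristic different from $p$, the element $\eta$ acts as zero on $\widetilde T$, and $T\simeq\widetilde T/p$.*

In topology one multiplies two configurations by placing them far apart. We show that this can be done algebraically after stabilization. The argument resembles Voevodsky's splitting of Mayer–Vietoris sequences for open subsets of the line.

In the next lemma, $R$ is any commutative algebra and $\nu:\mathrm{FEt}\to\mathrm{GL}_1(R)$ is any $\mathbb E_\infty$-map. Write $\nu(f)=\nu(V(f))$ and $u=\nu(x)\in\pi_{0,0}R$. Let $\gamma$ be the deck transformation of $\mathrm{Th}(\widetilde X)$, so that $\mathrm{Th}(X)$ is the cofiber of $\gamma-1$.

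The vertex $i\in\mathbb Z$ gives a map $\iota_i:R\to\mathrm{Th}(\widetilde X)$. An edge $(i;f)$ over a smooth scheme $U$ gives a homotopy
$$\iota_i\simeq\iota_{i+\deg f}\circ\nu(f)\quad\text{over }U.\tag{4}$$
This fixes our convention for the direction of monodromy.

**Lemma 5.2.** *If $\alpha\in\pi_{*,*}R$ and $\iota_0\alpha=0$, then $\alpha$ acts as zero on $\mathrm{Th}(\widetilde X)$. Moreover, $\gamma$ is multiplication by $u^{-1}$.*

*Proof.* Let $P_\bullet=\widetilde X_\bullet\times\widetilde X_\bullet$. For a point $((i;f_1,\dots,f_j),(i';g_1,\dots,g_j))$ of $P_j$, consider the resultant of $\prod f_l(x-c)$ and $\prod g_l(x)$. Up to sign it is monic in $c$. Its zero locus in $P_j\times\mathbb A^1$ is therefore finite over $P_j$, and closed in $P_j\times\mathbb P^1$.

Let $U_j\subset P_j\times\mathbb A^1$ and $U_j^+\subset P_j\times\mathbb P^1$ be the complements of this locus. They form simplicial subschemes, because the face maps replace the two products by divisors of them. The square
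$$\begin{array}{ccc}U&\to&U^+\\ \downarrow&&\downarrow\\ P\times\mathbb A^1&\to&P\times\mathbb P^1\end{array}$$
is a levelwise Zariski pushout over $P$. So it gives a pushout, and hence a pullback, of Thom spectra.

The section at $\infty$ lands in $U^+$. Fix a homotopy between $0,\infty:\mathbf 1\to\Sigma^\infty_+\mathbb P^1$. The pullback property then gives a section $s:\mathrm{Th}(P)\to\mathrm{Th}(U)$ of the projection. It is natural under pullback along simplicial maps to $P$.

Define $\mu:U\to\widetilde X$ by $(i+i';\,f_l(x-c)g_l(x))$. The zero scheme of $f_l(x-c)g_l(x)$ is canonically $V(f_l)\sqcup V(g_l)$, so $\mu$ is a map over $B\mathrm{FEt}$. We obtain a pairing
$$m=\mu s:\mathrm{Th}(\widetilde X)\otimes_R\mathrm{Th}(\widetilde X)\to\mathrm{Th}(\widetilde X).$$
Naturality gives $m(\gamma\otimes1)=\gamma m$. Over $\{0\}\times\widetilde X$ the map $\mu$ is the projection, so $m(\iota_0\otimes1)=\mathrm{id}$.

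It follows that $\alpha$ acts as $m(\iota_0\alpha\otimes1)$, which proves the first claim. It also follows that $\gamma=m(\iota_1\otimes1)$, and this is $u^{-1}$ by (4). ∎

*Proof of Proposition 5.1.* We use Morel's identification of $\bigoplus_n\pi_{-n,-n}\mathbf 1$ with Milnor–Witt K-theory [Mor12]. For odd $p$ it gives $\eta=\eta e_-$ and $e_-=-\eta[-1]/2$. So $u\equiv1-p$ modulo $\eta$ for every $p$. If the characteristic is 2, then $p$ is odd and $\eta=0$ in $R$.

Otherwise, consider the edge $x^2-a$ over $\mathbb G_m=\operator{Spec}k[a^{\pm1}]$. Comparing it with two edges of degree one, (4) gives
$$\iota_0\circ\big(\nu(x^2-a)-u^2\big)=0\quad\text{over }\mathbb G_m.\tag{5}$$

On Grothendieck–Witt rings the motivic norm agrees with Rost's [BH21, §10]. For a quadratic extension, this satisfies $N(v+v')=N(v)+N(v')+\mathrm{tr}(v\bar v')$. Taking $v=1$ and $v'=-1$ for $k(\sqrt a)/k(a)$, we find
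$$N(-1)-1=\mathrm{tr}(1)-2=\langle2\rangle+\langle2a\rangle-2=(2\langle2\rangle-2)+\langle2\rangle\eta[a].$$
The group $[\Sigma^\infty_+\mathbb G_m,\mathbf 1]=\pi_{0,0}\oplus\pi_{1,1}$ injects into $\mathrm{GW}(k(a))$. So the $\pi_{1,1}$-component of $N(-1)-1$ is $\langle2\rangle\eta$.

Take this component of (5), after multiplying by $e_-$ if $p$ is odd. We obtain $\iota_0\eta=0$. By Lemma 5.2, $\eta$ acts as zero on $\widetilde T$. Consequently $\gamma-1=(1-p)^{-1}-1$ is a unit multiple of $p$, and its cofiber is $T$. ∎

## 6. Descent from the complex numbers

In this section we prove Theorem 1.3. The point is that the special fiber of a Tate motive does not depend on the base.

### 6.1. Tate motives over $\mathbb Z[1/p]$

**Recollection 6.1.** Let $\Lambda$ be $\mathbb Z_{(p)}$, $\mathbb F_p$ or $\mathbb Q$, and let the base be $S$ or a field. Call an $\mathrm M\Lambda$-module *effective Tate* if it lies in the localizing subcategory generated by the $\Lambda(w)$ with $w\ge0$.

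The motivic cohomology of the base vanishes in negative weights and is $\Lambda$ in weight zero. Hence an effective Tate module $N$ has a natural tower $\cdots\to f_1N\to f_0N=N$. Here $f_wN$ is generated by twists of weight at least $w$, and
$$f_wN/f_{w+1}N\simeq\mathrm{gr}_w(N)\otimes_\Lambda\Lambda(w)$$
for a complex of $\Lambda$-modules $\mathrm{gr}_w(N)$. These constructions commute with colimits, base change and change of coefficients, as one checks on generators.

Over $\mathbb C$ and with $\Lambda=\mathbb F_p$, the dual of $\mathrm{gr}_w(N)$ is the mapping spectrum from $N$ to the cofiber of $\tau:\mathbb F_p(w-1)\to\mathbb F_p(w)$.

**Lemma 6.2.** *Over $S$, the motive $M(C_\lambda;\mathbb Z_{(p)})$ lies in the thick subcategory generated by the $\mathbb Z_{(p)}(w)$ with $w\ge0$. The same holds for $M(D_n;\mathbb Z_{(p)})$.*

*Proof.* For $\pi:V\to S$, put $h_c(V)=\pi_!\pi^*\mathrm M\mathbb Z_{(p)}$. Let $n=|\lambda|$. By purity, $M(C_\lambda)=h_c(C_\lambda)(n)[2n]$. We show by induction on $n$ that $h_c(C_\lambda)$ is finitely built from twists of weights $-n,\dots,0$.

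Let $\mu=(\mu_v)$ be a family of non-negative integers indexed by $v\in\mathbb N^j\setminus0$, with $\sum\mu_vv=\lambda$. It determines a finite map
$$\mathbb A^\mu\to\mathbb A^\lambda,\qquad(g_v)\mapsto\Big(\prod_vg_v^{v_i}\Big)_{i=1}^j .$$
The union of the images with $|\mu|\le m$ is the closed set $Z_m$ of tuples with at most $m$ distinct roots in all. The restriction
$$\coprod_{|\mu|=m}C_\mu\to Z_m\setminus Z_{m-1}$$
is finite and bijective on geometric points. It is therefore a universal homeomorphism.

Universal homeomorphisms of $\mathbb Z[1/p]$-schemes induce equivalences on $p$-local motivic spectra [EK20, Theorem 2.1.1]. So $h_c(Z_m\setminus Z_{m-1})\simeq\bigoplus h_c(C_\mu)$. The open stratum $m=n$ is $C_\lambda$, and $h_c(\mathbb A^\lambda)=\mathbb Z_{(p)}(-n)[-2n]$. Localization and the inductive hypothesis prove the claim.

Finally, the skeletal filtration builds $M(D_n)$ from finitely many shifts of the $M(C_\lambda)$. ∎

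### 6.2. The proof of Theorem 1.3

By base change it suffices to work over $S$. Equivalences over $S$ are detected on residue fields [BH21, Proposition B.3]. Let $k$ be such a field.

*Proof of (1).* Let $N$ be the cofiber of
$$\mathrm M\mathbb F_p\otimes\theta:M(X;\mathbb F_p)\to\mathrm M\mathbb F_p\otimes\mathrm M\mathbb F_p .$$
It is effective Tate over $S$ by Lemma 6.2 and Recollection 1.6. Over $\mathbb C$ its cohomology vanishes by Corollary 4.2. Hence $\mathrm{gr}_w(N)=0$ for all $w$, and so $N_k\simeq f_qN_k$ for all $q$.

Corollary 4.2 also shows that $\mathrm{gr}_wM(D_n;\mathbb F_p)$ lies in degrees at least $2w$. The module $\mathbb F_p(w)[a]$ is $(a-w)$-connective over $k$, and each $M(D_n;\mathbb F_p)$ has a finite tower. It follows that $f_qM(X;\mathbb F_p)_k$ is $q$-connective.

The same holds for $f_q(\mathrm M\mathbb F_p\otimes\mathrm M\mathbb F_p)_k$. Thus $N_k$ is infinitely connective, and so it is zero.

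Now let $E$ be the cofiber of $\theta_k$. It is connective. By Proposition 5.1, both $p$ and $\eta$ act nilpotently on it. Suppose that $E\ne0$, and let $\pi$ be its lowest nonzero homotopy module. We have
$$\underline\pi_0\mathrm M\mathbb F_p=\underline K^{MW}_*/(p,\eta)$$
by [Hoy15, §7]. Therefore $\pi/(p,\eta)$ is a homotopy module of $\mathrm M\mathbb F_p\otimes E=N_k=0$. Nilpotence gives $\pi=0$, a contradiction. ∎

*Proof of (2).* By (1) and Proposition 5.1, we may regard $\widetilde\theta_k/p$ as an endomorphism of $\mathrm M\mathbb F_p$. It is nonzero because $\widetilde\theta$ is unital. Since $\mathcal A^{0,0}=\mathbb F_p$, it is an equivalence. It remains to work rationally.

We claim that $M(D_n;\mathbb Q)_k=0$ for $n\ge2$. This motive is the sign summand of $M(F_n;\mathbb Q)[n]$. By the Gysin sequence for deletion and restriction, the hyperplane complement $F_n$ has $\mathrm{gr}_w$ concentrated in degree $w$. So $\mathrm{gr}_wM(D_n;\mathbb Q)$ lies in a single degree, and it suffices to compute its Euler characteristic.

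By Lemma 6.2 we may do this modulo $p$. By Corollary 4.2, the answer is the coefficient of $y^nz^w$ in
$$\frac{\prod_{i\ge0}(1-y^{p^i}z^{p^i-1})}{\prod_{i\ge1}(1-y^{p^i}z^{p^i-1})}=1-y .$$
This proves the claim. Since $X^{\le1}$ is motivically a circle, $M(X;\mathbb Q)\simeq\mathbb Q\oplus\mathbb Q[1]$.

Apply Lemma 5.2 with $R=\mathrm M\mathbb Q$ and $\nu$ trivial. It gives
$$M(X;\mathbb Q)\simeq M(\widetilde X;\mathbb Q)\oplus M(\widetilde X;\mathbb Q)[1].$$
Hence $M(\widetilde X;\mathbb Q)\simeq\mathbb Q$.

The spectrum $\mathrm M\mathbb Q$ is the summand $\mathbf 1_{\mathbb Q}^+$ of the rational sphere [CD19, §16.2]. Since $\eta$ acts as zero on $\widetilde T_k$, we obtain
$$\widetilde T_k\otimes\mathbb Q\simeq\mathrm M\mathbb Q\otimes\widetilde T_k\simeq M(\widetilde X;\mathbb Q)\simeq\mathrm M\mathbb Q .$$
The unital map $\widetilde\theta_k$ is therefore a rational equivalence. ∎

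*Proof of (3).* The map $N(-1)$ is defined for $R=\mathbf 1$. By Lemma 5.2, the resulting Thom spectrum of $X$ is the cofiber of multiplication by $2$ on that of $\widetilde X$. It is thus already 2-local, and it agrees with $T$.

For the last assertion we may work over the prime field and then pull back. The sheaf $\underline{\mathrm{GW}}^\times$ is strictly $\mathbb A^1$-invariant [Bac18]. So all homotopy sheaves of the connected space $B\mathrm{GL}_1(\mathbf 1)$ are strictly $\mathbb A^1$-invariant, and it is a motivic space [Mor12]. The lift of $\varphi$ therefore extends to $L_{\mathrm{mot}}X$.

Motivic localization commutes with pullback along the map of motivic spaces $*\to B\mathrm{GL}_1(\mathbf 1)$ [Hoy17, Proposition 3.15]. By Recollection 2.1, the Thom spectrum is unchanged. ∎

### 6.3. The corollaries

*Proof of Corollary 1.7.* The space $X^{\le n}$ is a finite colimit of smooth schemes, so its Thom spectrum is compact.

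The equalities in the proof of Corollary 4.2 show that $H^{*,*}(X)\to H^{*,*}(X^{\le n})$ is a surjection onto a free module. A finite Tate $\mathrm M\mathbb F_2$-module over $\mathbb C$ is a sum of shifted twists and cofibers of powers of $\tau$. Freeness excludes the latter. So the homology in question embeds as a direct summand of the dual Steenrod algebra.

A graded direct summand of a free $\mathbb F_2[\tau]$-module is determined by its image on setting $\tau=1$. Here that image is the span of the conjugate monomials of size at most $n$, by Mahowald's calculation for the configuration filtration of $\Omega^2S^3$ [Mah77]. ∎

*Proof of Corollary 1.8.* The composite of $N(-1)$ with $\mathrm{GL}_1(\mathbf 1)\to\mathrm{GL}_1(E)$ is the map which Recollection 2.2 attaches to $-1\in\pi_{0,0}E$. Since $-1=1$ there, it is null as an $\mathbb E_\infty$-map.

By Theorem 1.3(3), the resulting Thom class is a unital map $\mathrm M\mathbb F_2\to E$. The composite $\mathrm M\mathbb F_2\otimes E\to E\otimes E\to E$ is the required retraction. ∎
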